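\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{re}}
\newcommand{\tO}{\widetilde{O}}

\title{Breaking the $\sqrt{\log n}$ Barrier for\\ Directed Single-Source Shortest Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Exact single-source shortest paths in a directed graph with arbitrary non-negative real weights can be computed in expected time $O(m\log^{0.497}n)$ in the comparison-addition model. All earlier bounds for sparse graphs are at least $m\sqrt{\log n}$. The new bound shows that $1/2$ is not the right exponent for this problem.
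\end{abstract}

\section{Introduction}

Let $G$ be a directed graph with $n$ vertices, $m$ edges and non-negative real weights. The single-source shortest path problem (SSSP) asks for the distance from a source $s$ to every vertex. For real weights the usual setting is the \emph{comparison-addition} model, in which weights can only be added and compared.

For four decades the best bound was the $O(m+n\log n)$ of Dijkstra's algorithm with Fibonacci heaps \cite{Dij59,FT87}. Duan, Mao, Mao, Shu and Yin \cite{DMMSY25} broke this sorting barrier with a deterministic $O(m\log^{2/3}n)$-time algorithm. Duan, Mao, Shu and Yin \cite{DMSY26} improved it to $O(m\sqrt{\log n}+\sqrt{mn\log n\log\log n})$. Grishin and Zabokritskiy \cite{GZ26} then reached $O(n\sqrt{\log n}\,(\log\log n)^{1/4})$ for $m=O(n)$.

These improvements stop at $\sqrt{\log n}$ for a common reason. They use a recursion with branching factor $2^t$. They explore the graph on each of its $(\log n)/t$ levels, and they pay $t$ once per edge to place a tentative distance in the right subproblem. The sum $(\log n)/t+t$ is never below $\sqrt{\log n}$.

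\subsection{Our results}

\begin{theorem}\label{thm:main}
There is a Las Vegas algorithm in the comparison-addition model that solves SSSP on directed graphs with non-negative real weights in expected time
\[
O\bigl(m\log^{69/139}n\cdot(\log\log n)^{O(1)}\bigr)=O(m\log^{0.497}n).
\]
\end{theorem}

Nothing is assumed about the graph or about the ratios between weights. The gain in the exponent is small and purely asymptotic, and we have not tried to optimize it. We do not reach linear time, and we do not know a deterministic algorithm with exponent below $1/2$.

\paragraph{Technical Overview.}
We keep the recursion of \cite{DMMSY25} but take $t$ smaller than $\sqrt{\log n}$. There are then $gt$ levels, where $g$ is a small power of $\log n$. We can afford to explore the graph only once in each \emph{phase} of $g$ levels.

In \cite{DMSY26}, exploration finds large connected sets inside the current subproblem. Their tentative distances tend to fall in the same child subproblem, because each edge has its ends separated only once. We must find such sets without exploring them again on every level. Three ideas are used.

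\begin{itemize}
\item \emph{Stored links.} We sample random \emph{centers}, and each center stores a link to the nearest other center. A chain of links is much cheaper to follow than the region around it is to explore. When links close a cycle we contract it, and one center continues the search for the whole cycle.

\item \emph{Cycles do not break.} Call a vertex \emph{good} if, at the end of the phase, it still reaches many vertices within the distance bound of its subproblem. The link of a good center cannot lead to a later subproblem. So a cycle of good centers stays together throughout the phase, and its contraction need not be revised.

\item \emph{Retiring the other vertices.} We cannot tell which vertices are good. Instead we occasionally compute a potential function that removes many vertices of small reach from all deeper phases. Their distances are then computed by a cheap separate routine. Each vertex is removed only once, so few of the centers we meet fail to be good.
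\end{itemize}

\subsection{Related Works}

For undirected real-weighted graphs, Pettie and Ramachandran \cite{PR05} gave a bound that depends on the weight ratio, and Duan, Mao, Shu and Yin \cite{DMSY23} first beat Dijkstra's bound for all weights; see also \cite{KR26}. A recent preprint \cite{GHM26} obtains $O(m(\log^*n)^2)$ in the undirected case. With integer weights on a word RAM, Thorup gave linear time for undirected graphs \cite{Tho99} and $O(m+n\log\log n)$ for directed graphs \cite{Tho04}. Negative real weights can be handled in $m^{1+o(1)}$ time \cite{HLLZ26}. If the vertices must be output in order of distance, Dijkstra's algorithm is optimal \cite{HHRTT24}.

Several of our tools are borrowed. The bounded recursion, partial executions and the block queue come from \cite{DMMSY25}. Local Dijkstra searches that discard small balls and group the remaining sources along trees come from \cite{DMSY26,DLX18}. Searching up to the nearest sampled vertex is used in \cite{DMSY23}, and growing a path while contracting its cycles in \cite{GGST86}. We also use reweighting by potentials \cite{Joh77}, pruned searches in random order \cite{Coh97}, and sampling to hit long paths \cite{UY91}.

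\section{Preliminaries}

We assume that every vertex is reachable from $s$ and that $n$ exceeds a suitable constant.

\paragraph{Constant-Degree Graph.}
Replacing each vertex by a cycle of zero-weight edges, as in \cite{DMMSY25}, gives an equivalent graph with $O(m)$ vertices and in- and out-degrees at most $2$. From now on $n$ is the number of vertices of this graph, and they are numbered $1,\dots,n$.

\paragraph{Comparison-Addition Model.}
Real numbers are added and compared at unit cost. All other computation takes place on a RAM with $O(\log n)$-bit words and random bits. We store a difference $a-b$ as the pair $(a,b)$, so subtraction is also available \cite{PR05}.

\paragraph{Lengths and Potentials.}
Edge $(u,v)$ of weight $w_{uv}$ gets the length $\ell(u,v)=(w_{uv},1,v-u)$, and the source starts with value $(0,0,s)$. Triples are added coordinatewise and compared lexicographically, and $\re x$ is the first coordinate of $x$. All lengths are positive. Paths from one vertex to different vertices have different lengths.

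A \emph{potential} is a function $\pi$ from vertices to $[0,\infty]$ with $\pi(u)\le\re\ell(u,v)+\pi(v)$ on every edge. A maximum of potentials is a potential. To \emph{shift} by $\pi$, delete the vertices with $\pi=\infty$, add $\pi(v)-\pi(u)$ to $\re\ell(u,v)$, and add $\pi(v)$ to the first coordinate of any value at $v$. The two properties above survive shifting.

\paragraph{Items and Instances.}
An \emph{item} $(v,x)$ offers the value $x$, its \emph{key}, at vertex $v$. Every item comes from the source or from an edge, so a call holds at most three items per vertex. The \emph{ball} of $(v,x)$ under a bound $B$ is $\{z:x+\dist(v,z)<B\}$.

An \emph{instance} $(G,S,B)$ consists of an induced subgraph, possibly shifted, and a set $S$ of items with keys below $B$. Its distances are $d(z)=\min_{(v,x)\in S}(x+\dist(v,z))$. An \emph{answer} is a bound $B'\le B$ together with the set $W=\{z:d(z)<B'\}$ and the values of $d$ on $W$. It is \emph{full} if $B'=B$ and \emph{partial} otherwise.

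\paragraph{Parameters.}
Let $L=\lceil\log n\rceil$ and $g=\lceil L^{1/139}\rceil$. Set
\begin{gather*}
t=g^{69},\qquad \tau=gt,\qquad f=t/g^2,\qquad K=g^3,\qquad q=g^6/t,\\
F=\lceil 200f\ln L\rceil,\qquad \Delta=(g+2)F,\qquad M_r=4\,(2^{\tau}L^{10})^r .
\end{gather*}
Then $L\le t\tau$ and $F<\Delta<t<\tau=o(L)$. The notation $\tO$ hides powers of $\log L$. In particular, a heap operation on $L^{O(1)}$ elements costs $\tO(1)$.

\section{The Main Result}

\subsection{The Algorithm}

The main procedure is \textsc{Phase}. It receives its items in \emph{bundles}, which are sorted arrays of at most $L$ items. The first item of a bundle is its \emph{front}, and the key of a bundle is the key of its front.

\begin{lemma}[Phases]\label{lem:phase}
Given a rank $r$ and an instance with at most $M_r$ items, \textsc{Phase} returns an answer $(B',W)$ with $|W|\le M_rL^6$. If the answer is partial, then $|W|\ge M_rL^5$.
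\end{lemma}

The top call has the source item, the bound $\infty$, and the least rank $r$ with $M_r\ge n$. Thus $r\le t$, and the answer is full. A phase of rank $0$ runs Dijkstra's algorithm for at most $M_0L^5$ vertices. For higher ranks we need three tools.

\paragraph{Finding Potentials.}
The first tool pushes the potential of many given vertices beyond radii that it does not know.

\begin{lemma}[Finding Potentials]\label{lem:potential}
Given a graph and a vertex set $Y$, \textsc{FindPotential} returns a potential $\pi$ in expected time $\tO(g^{63}|Y|+\tau)$ such that:
\begin{enumerate}
\item[(a)] With probability $1-n^{-\omega(1)}$, every set $\{z:\re\dist(v,z)<\pi(v)\}$ has at most $L^2$ vertices.
\item[(b)] Fix a vertex set $U$, a subset $Y'\subseteq Y$, and radii $R_y\le\infty$. Suppose that for each $y\in Y'$ the set $V_y=\{z:\re\dist(y,z)<R_y\}$ lies in $U$ and has at most $\tau$ vertices. Then the expected number of $y\in Y'$ with $\pi(y)\ge R_y$ is at least $(|Y'|-|U|/g^7)/4$.
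\end{enumerate}
\end{lemma}

The procedure is Algorithm~\ref{alg:potential}. Its subroutine $\textsc{Evaluate}(Z)$ makes each vertex a \emph{hub} with probability $1/(2\tau)$, using fresh coins. Hubs and vertices outside $Z$ are \emph{terminals}. The subroutine finds, for each vertex of $Z$, the nearest terminal and the distance to it, which is $\infty$ if none is reachable.

\begin{algorithm}[ht]
\caption{Finding Potentials}\label{alg:potential}
\begin{algorithmic}[1]
\Function{FindPotential}{$G,Y$}
\State $Z\gets Y$;\quad $\rho\gets g^{14}$;\quad $k\gets\lceil g^7|Y|/\rho\rceil$
\For{$k$ rounds}
  \State pick $y\in Y$ uniformly and list the $\tau$ vertices nearest to $y$ in order
  \State add to $Z$ the first $\rho$ of them that are outside $Z$ (all, if there are fewer)
\EndFor
\For{$2\rho$ rounds}
  \State $\textsc{Evaluate}(Z)$; add to $Z$ the nearest terminal of every $y\in Y$ that has one
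\EndFor
\State $\textsc{Evaluate}(Z)$; \Return $\pi(v)=\re(\text{distance from $v$ to its nearest terminal})$
\EndFunction
\end{algorithmic}
\end{algorithm}

\begin{proof}
To implement \textsc{Evaluate}, sample each vertex of $Z$ with probability $1/\sqrt\tau$. From each sampled vertex run Dijkstra's algorithm up to the first terminal, at expected cost $\tO(\tau)$. Then run Bellman--Ford backwards inside $Z$ from the sampled vertices and the terminals, processing only vertices whose value has just changed. A vertex is final after as many rounds as its shortest path has edges before the first sampled vertex or terminal. This is $O(\sqrt\tau)$ in expectation, so one evaluation costs $\tO(|Z|\sqrt\tau)$. As $|Z|=O(\rho|Y|)$, the total is $\tO(k\tau+\rho^2\sqrt\tau\,|Y|)$, as claimed.

A distance to a set is a potential. Part (a) holds because the $L^2$ vertices nearest to $v$ contain no hub with probability at most $e^{-L^2/(2\tau)}$.

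For (b), call $y\in Y'$ \emph{deficient} if $|V_y\setminus Z|>\rho$. The set $V_y$ is an initial segment of the distance order from $y$. So a round of the first loop that picks a deficient vertex adds $\rho$ new vertices of $U$, and there are at most $|U|/\rho$ such rounds. The number of deficient vertices never grows. Hence its expectation after the loop is at most $|Y||U|/(k\rho)\le|U|/g^7$.

Let $y$ be non-deficient. In each evaluation $V_y$ has no hub with probability at least $1/2$. If this happens and $V_y\not\subseteq Z$, the nearest terminal of $y$ is in $V_y\setminus Z$. So with probability at least $1/2$ the second loop ends with $V_y\subseteq Z$. With probability at least $1/2$ the last evaluation then has no terminal in $V_y$, which means $\pi(y)\ge R_y$.
\end{proof}

\begin{lemma}[Small Balls]\label{lem:small}
If every item of $(G,S,B)$ has a ball of at most $L^3$ vertices, the full answer $W$ can be found in expected time $\tO(|S|+|W|)$.
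\end{lemma}

\begin{proof}
Take the items in random order. From each, run Dijkstra's algorithm below $B$, entering only vertices whose value strictly improves. The first $\lfloor|S|/L^3\rfloor$ searches cost $\tO(|S|)$. The $i$-th search enters a given vertex with probability at most $1/i$. Over the remaining searches these probabilities sum to $O(\log L)$.
\end{proof}

The third tool is the block list of \cite[Lemma 3.3]{DMMSY25}, with a new way to build it. It stores elements in a sorted sequence of unsorted blocks of size $O(M)$. At most three elements share a key.

\begin{lemma}[Queue]\label{lem:queue}
A queue with parameter $M\ge4$, bound $B$ and at most $b\ge2$ blocks supports the following operations, with amortized costs.
\begin{description}
\item[Insert] adds an element in time $O(\log b)$.
\item[Pull] returns the $(M+1)$-st smallest key $\hat B$, or $\hat B=B$ if there is none. It removes and returns all elements with keys below $\hat B$, in $O(1)$ time each.
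\item[Prepend] receives a sorted sequence of blocks of size $O(M)$ whose keys are no larger than those present. It costs $O(\log b)$ per block received, and $N$ elements add $O(1+N/M)$ blocks.
\item[Build] creates the queue from a list of $N\le2^tM$ elements, where $M\ge L^{10}$. Call two neighbors in the list a \emph{jump} if their ranks differ by more than $2M$. With $a$ jumps the expected time is $O(N+at)$.
\end{description}
\end{lemma}

\begin{proof}
Keep the block boundaries in a balanced search tree, and split an overfull block at its median. For \textsc{Pull}, gather blocks from the beginning until they hold more than $M$ elements, select, and put the rest back as one block. For \textsc{Prepend}, concatenate consecutive small blocks.

For \textsc{Build} with $N>M$, sample each element with probability $L^2/M$, sort the sample, and use every $L^2$-th sampled key as a boundary. With probability $1-n^{-\omega(1)}$ all blocks have at most $2M$ elements, and all but the last have at least $M/2$; otherwise we sort. Locate each element by a doubling search from the block of its predecessor in the list. This costs $O(t)$ at a jump and $O(1)$ elsewhere.
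\end{proof}

\paragraph{One Phase.}
A phase of rank $r\ge1$ is a recursion tree of calls to \textsc{Node} (Algorithm~\ref{alg:node}), with leaves at depth $g$. The root receives the instance. A node of depth $i$ receives at most $C_i=M_r/2^{it}$ bundles. The phase keeps its own labels $\hat d$, initially $\infty$. It \emph{reports} vertices as their distances become known, and it outputs the reported vertices.

For a node $I$, let $G_I$ be the graph on the vertices that are unreported when $I$ starts, with distances $\dist_I$. Let $B_I$ and $B'_I$ be the bounds that $I$ receives and returns. Let $U_I$ be the set of vertices reported while $I$ is open, that is, between its start and its return. The node is \emph{full} if $B'_I=B_I$ and \emph{partial} otherwise.

\begin{algorithm}[ht]
\caption{A node $I$ of depth $i$}\label{alg:node}
\begin{algorithmic}[1]
\Function{Node}{$i,B,\mathcal S$}
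\For{each bundle of $\mathcal S$}\label{ln:filter}
  \While{its front is at a reported vertex, or has fewer than $F$ vertices in its ball under $B$ in $G_I$}
    \State remove the front; in the second case \emph{resolve} it by lowering $\hat d$ on its ball
  \EndWhile
\EndFor
\If{$i=g$}
  \State $\pi\gets$ the maximum of $0$ and the potentials $\pi_J$ of the ancestors $J$ in this phase
  \State $(B',W)\gets\textsc{Exact}(G_I,\text{remaining items},B,\pi)$; lower $\hat d$ on $W$
\Else
  \State $W\gets\emptyset$; list the remaining bundles by \textsc{Order}, which also gives a set $Y_I$
  \State if $Y_I\neq\emptyset$, then with probability $q$ set $\pi_I\gets\textsc{FindPotential}(G_I,Y_I)$
  \State \textsc{Build} a queue $\mathcal D$ from the list, with parameter $C_{i+1}$ and bound $B$
  \Repeat
    \State move each item of the pool to the queue of the deepest open node whose bound exceeds its key
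    \If{$\mathcal D$ is empty} $B'\gets B$; \textbf{break} \EndIf
    \State $(\hat B,\mathcal S')\gets\mathcal D.\textsc{Pull}()$
    \State from each bundle of $\mathcal S'$ split off the keys $\ge\hat B$, and \textsc{Insert} that part into $\mathcal D$
    \State $B'\gets\textsc{Node}(i+1,\hat B,\mathcal S')$; \textsc{Prepend} the blocks it hands back
  \Until{at least $C_iL^5$ vertices have been reported since $I$ started}
\EndIf
\State \textsc{Report}; \Return $B'$
\EndFunction
\end{algorithmic}
\end{algorithm}

\textsc{Report} has three steps.
\begin{enumerate}
\item Report every unreported vertex with $\hat d<B'$ that lies in $W$ or in a ball resolved at $I$.
\item While some edge $(u,z)$ has $u$ newly reported, $z$ unreported and $\hat d[u]+\ell(u,z)<B'$, report $z$.
\item For every edge $(u,z)$ with $u$ newly reported and $z$ still unreported, create the item $(z,\hat d[u]+\ell(u,z))$ if its key is below the bound of the phase.
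\end{enumerate}
An inner node hands back the blocks of its queue. A leaf hands back two kinds of items: the new ones with $u\in W$ and key below $B$, and those given to \textsc{Exact} whose vertices remain unreported. It cuts them by repeated medians into blocks of size at most $C_g$. All other new items go to the \emph{pool}, a list shared by the phase. So do the items resolved at $I$ whose vertices remain unreported. Each item in the pool or handed back by a leaf is a bundle by itself.

\paragraph{Passing to the Next Phase.}
Let $M=M_{r-1}$ and $N=ML^{15}=C_gL^5$. The procedure \textsc{Exact} (Algorithm~\ref{alg:exact}) uses $\pi$ to save time, but its answer will not depend on $\pi$. If $B=\infty$ we read $B^-=\infty$.

\begin{algorithm}[ht]
\caption{Passing to the next phase}\label{alg:exact}
\begin{algorithmic}[1]
\Function{Exact}{$G,S,B,\pi$}
\State $W\gets\emptyset$; $B^-\gets(\re B,-1,0)$
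\State keep items with keys below $B^-$ in a queue with parameter $M$ and bound $B^-$, the others in a list
\While{the queue is not empty and $|W|\le N-ML^{10}$}
  \State $(\hat B,S')\gets\textsc{Pull}()$; drop the items at vertices of $W$
  \State shift $G-W$ and $S'$ by $\pi$; set aside the items with shifted key $\ge\hat B$
  \State form bundles, setting aside further items\label{ln:bundle}
  \State $(B',W_1)\gets\textsc{Phase}$ of rank $r-1$ on the bundles, in the shifted graph, with bound $\hat B$
  \State $X\gets$ the items set aside, the other items of $S'$ outside $W_1$, and the items of edges leaving $W_1$
  \State apply Lemma~\ref{lem:small} to the items of $X$ with keys below $B'$, in the unshifted graph $G-W$\label{ln:catch}
  \State add both outputs to $W$, taking the smaller unshifted value at each vertex
  \State store the items of $S'$ outside $W$, and the items below $B$ of the new edges leaving $W$
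\EndWhile
\State finish by Dijkstra's algorithm, stopping at $B$ or at the $(N+1)$-st vertex\label{ln:finish}
\EndFunction
\end{algorithmic}
\end{algorithm}

Line~\ref{ln:bundle} follows \cite{DMSY26}. From each remaining item run Dijkstra's algorithm below $\hat B$ in the shifted graph, until it has scanned $t$ vertices or touches a tree built earlier. In both cases add the search tree to the forest. If the search runs out first, set the item aside. Cut the Euler tour of each tree into \emph{stretches} of $t$ edges, the last possibly shorter, and assign each vertex to one stretch containing it. The items of a stretch form a bundle.

If a ball on line~\ref{ln:catch} is found to exceed $L^3$ vertices, we abandon the run and use Dijkstra's algorithm on the input. We will see that this has probability $n^{-\omega(1)}$. It adds $o(1)$ to the expected time, and we otherwise ignore it.

\paragraph{Ordering the Bundles.}
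\textsc{Order} affects only the running time. Its aim is a list with few jumps. In each phase, every vertex is a \emph{center} independently with probability $1/f$. A coin is inspected only when a search scans its vertex.

The centers are partitioned into \emph{classes}, initially singletons. A class has a \emph{leader} $p$ among its members, and a rooted \emph{forest} of graph edges with labels $\lambda$. Initially the forest is $\{p\}$ with $\lambda(p)=0$. There are two operations at a node $I$.
\begin{description}
\item[Clean.] Delete the reported vertices. Then delete every tree that has fewer than $\Delta$ vertices and does not contain $p$. Surviving labels are unchanged.
\item[Extend.] Among the edges $(u,v)$ of $G_I$ that leave the forest, take one minimizing $\lambda(u)+\ell(u,v)$. Add $v$ as a child of $u$ with this label.
\end{description}
A forest will contain at most one center that is not a member. This center is the \emph{target}, and we say that the class has a \emph{link} to it.

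\textsc{Order} takes the surviving fronts in random order. For each, let $c$ be the first center among the $F$ vertices scanned from it in the loop on line~\ref{ln:filter}. If $c$ exists, run $\textsc{Walk}(c)$. A \emph{step} is one extension or one deletion. A walk \emph{halts} at its current class if it would need more than $t$ steps, or if an extension is impossible. Marks are local to the node. The set $Y_I$ consists of the $F$ vertices scanned from each surviving front and all vertices added by extensions at $I$.

\begin{algorithm}[ht]
\caption{Following links}\label{alg:walk}
\begin{algorithmic}[1]
\Function{Walk}{$c$}
\Loop
  \State $A\gets$ the class of $c$
  \If{$A$ was marked by an earlier walk} \Return \EndIf
  \If{$A$ was marked by this walk}
    \State merge the cycle of classes just closed into one marked class $A$
    \State keep only the leader and forest of a part with the most members
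  \Else
    \State mark $A$
    \If{$A$ has a reported member, or this walk has marked at least $K$ centers} halt \EndIf
    \State clean $A$
  \EndIf
  \State extend $A$ until it has a target; $c\gets$ the target \Comment{the link is \emph{followed}}
\EndLoop
\EndFunction
\end{algorithmic}
\end{algorithm}

Every class has fewer than $K$ members, and the followed links between the final classes form no cycle. We turn them into a rooted forest $H$. Each front or followed link that arrives at a center $c$ has an \emph{access path} ending at $c$:
\begin{itemize}
\item for a front, its search path to $c$;
\item for a link that is the only arrival at $c$, the single vertex $c$;
\item for any other link, the last $\Delta$ vertices of the tree path to $c$, or the whole path if it is shorter.
\end{itemize}
Build a tree $T_c$ rooted at $c$, on its own copies of vertices, by adding each access path up to its first vertex already in $T_c$. In $H$, the root of $T_c$ is a child of the class of $c$. A front, or a class with a followed link, is a child of the first vertex of its access path. \textsc{Order} lists the fronts in preorder of $H$, followed by the fronts that found no center.

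All changes that $I$ makes to classes and forests are undone when $I$ returns. Thus a node sees only the work of its ancestors.

\begin{remark}[Implementation]\label{rem:impl}
A forest is stored with Euler-tour trees \cite{HK99} and a heap of its outgoing edges. An extension registers the forest with the new vertex, so that the forest is notified when that vertex is reported. Discarding an obsolete heap entry or notification counts as a deletion step. Choices are made in order of vertex number, and an interrupted cleaning resumes at the next visit. A forest has at most $\tau+1$ vertices. So each step, and its undoing, costs $\tO(1)$.

Graphs are never copied. A call flags the vertices it removes and clears the flags on return. Each vertex keeps a stack of accumulated potentials, with one entry for each open phase that has assigned it one. A shifted length is then available in constant time. Labels and coins use one array per rank, in $O(tn)$ space.
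\end{remark}

\subsection{Observations and Discussions on the Algorithm}

This subsection is informal. The proofs follow in the next two.

\paragraph{Why the recursion ignores the centers.}
Centers determine the sets $Y_I$, and so the potentials. If potentials could change where a leaf stops, later graphs $G_I$ would depend on the centers, and sampling arguments would fail. This is why \textsc{Exact} stops at a prescribed vertex.

\paragraph{Why large trees are kept.}
Deleting one vertex can disconnect most of a forest, and searching again would be too slow. A large tree contains a member of the class, so it is still connected to the class in the graph. We keep such a tree with its old labels.

\paragraph{Running time.}
The budget is $\tO(tn)$. A vertex takes part in $O(t)$ phases and $O(gt)$ nodes. There are $O(n)$ queue insertions of cost $t$ and $O(gn)$ walks. Links are repaired $\tO(gn)$ times, at cost about $gF=\tO(t/g)$ each. A typical tree of $H$ has $K$ centers, so there are about $gtn/(fK)=n$ trees, each causing $O(1)$ jumps. A center that is not good can spoil $Kg$ walks. The potentials keep the number of such centers that we meet down to $O(n/g^4)$.

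\subsection{Correctness Analysis}

We prove Lemma~\ref{lem:phase} by induction on the rank. Rank $0$ is clear, so assume it for rank $r-1$.

\begin{lemma}\label{lem:exact}
\textsc{Exact} returns the answer whose bound is the smaller of $B$ and the $(N+1)$-st smallest distance of its instance.
\end{lemma}

\begin{proof}
Before each iteration, $W$ is an initial segment of the distance order. The remaining distances below $\hat B$ are the distances from $S'$ in $G-W$. Consider a shortest path from an item of $S'$ with value below $B'$. If the item is in $X$, line~\ref{ln:catch} finds the path. Otherwise the item was given to the phase and its vertex is in $W_1$. The phase found the right value at the last vertex of the path in $W_1$, and the next edge, if any, gives an item of $X$. Since $\pi\ge0$, the vertices of $W_1$ have unshifted values below $B'$. So the iteration adds exactly the remaining vertices with distance below $B'$.

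Assume the event of Lemma~\ref{lem:potential}(a) for all potentials. If $(v,x)$ has shifted key at least $B'$, every $z$ in its ball satisfies $\re\dist(v,z)<\pi(v)$. Its ball then has at most $L^2$ vertices. Any other item of $X$ has a shifted ball of fewer than $t$ vertices under $\hat B$. Fewer than $2t$ edges leave that ball, each with shifted key at least $\hat B$. So its unshifted ball has at most $t+2tL^2\le L^3$ vertices. This proves the claim about abandoning the run.

As $|X|\le3ML^6$, an iteration adds at most $ML^{10}$ vertices. The loop therefore ends with $|W|\le N$, and line~\ref{ln:finish} stops at the stated bound.
\end{proof}

Now let $d$ denote the distances in the instance of the current phase. An item is \emph{pending} if it is in a queue, in the pool, or being handed back.

\begin{lemma}\label{lem:invariant}
When a node $I$ returns:
\begin{enumerate}
\item[(a)] Every pending item has key at least $B'_I$. Every item at an unreported vertex is pending or resolved at a proper ancestor of $I$.
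\item[(b)] Every reported vertex $v$ has $\hat d[v]=d(v)<B'_I$.
\item[(c)] If $v$ is unreported and $d(v)<B'_I$, then some item $(y,x)$ resolved at a proper ancestor $J$ has $x+\dist_J(y,v)=d(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the order in which nodes return. A child receives all pending items below its bound, and hands back only keys that are at least its returned bound. New items have keys at least $B'_I$ by step 2 of \textsc{Report}. An item that is resolved at $I$ or given to \textsc{Exact} either has its vertex reported, or has key at least $B'_I$ and becomes pending again. This gives (a).

Labels are never below $d$. Let $v$ be unreported just before \textsc{Report}, with $d(v)<B'_I$. On a shortest path to $v$, let $y$ be the first vertex of the maximal unreported suffix. The item $(y,d(y))$ was in the input or was created earlier, and it is not pending. So it was given to \textsc{Exact} at $I$, or resolved at $I$ or at an ancestor. In every case $\hat d[v]=d(v)$. Either $v$ is reported now, or the item was resolved at a proper ancestor. This gives (c). It also gives (b), because only vertices with $d<B'_I$ are reported.
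\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
The root has no proper ancestor, so it reports exactly the vertices with $d<B'$. A partial node of depth $i$ reports at least $C_iL^5$ vertices. At the last time the pool was emptied, at most $\sum_iC_iL^5\le2M_rL^5$ vertices had been reported. The later ones come from one call of \textsc{Exact} and from balls resolved along one root-to-leaf path. There are at most $N+2M_rLF$ of them, so $|W|\le M_rL^6$.
\end{proof}

For $v$ in $G_I$, let $\Gamma_I(v)$ be the ball of $(v,d(v))$ under $B'_I$ in $G_I$.

\begin{lemma}[Closure]\label{lem:closure}
\begin{enumerate}
\item[(a)] If $v\in U_I$, then $\Gamma_I(v)\subseteq U_I$. At a full node $I$, the vertex of every surviving front is in $U_I$.
\item[(b)] If $d(v)<B'_I$ and $v$ is unreported when $I$ returns, then $|\Gamma_J(v)|<F$ for $J=I$ and for every later node $J$ with $v$ in $G_J$.
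\end{enumerate}
\end{lemma}

\begin{proof}
An item received by $I$, or created while $I$ is open, is not resolved at a proper ancestor. If its key is below $B'_I$, its vertex is reported by the time $I$ returns, by Lemma~\ref{lem:invariant}(a). Together with step 2 of \textsc{Report}, this gives (a) by induction along a path. In (b), $v$ is reported by the time the ancestor in Lemma~\ref{lem:invariant}(c) returns. So $J$ lies below that ancestor, and $\Gamma_J(v)$ is contained in the resolved ball.
\end{proof}

\subsection{Time Complexity Analysis}

By Lemma~\ref{lem:exact}, the input of a phase determines its nodes, their bundles and bounds, and the sets $U_I$. \emph{None of these depends on the centers of the phase.} We take expectations in a phase conditional on its input, and then sum over phases. All counts below are totals over the whole run.

An edge is \emph{cut at} an inner node $I$ if both its ends are in $U_I$ but no child $J$ has both in $U_J$. An item is \emph{wasted} each time it is given to a partial node, or is pulled by \textsc{Exact} for a partial phase.

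\begin{lemma}\label{lem:count}
\begin{enumerate}
\item[(a)] The outputs of all phases have total size $O(tn)$, and $\sum_I|U_I|=O(gtn)$. Each edge is cut at most once.
\item[(b)] Items are wasted $O(n/L^3)$ times.
\item[(c)] There are $O(gn)$ surviving fronts, counted over all nodes.
\item[(d)] Apart from \textsc{Order}, \textsc{FindPotential} and the jumps in \textsc{Build}, the expected time is $\tO(tn)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sets $U_I$ of all phases are nested along the recursion and otherwise disjoint. This gives (a). A partial node of depth $i$ has at most $C_iL$ items and $|U_I|\ge C_iL^5$, and likewise for a partial phase. Since $gt=O(L)$, (b) follows.

Identify an item with its edge. Once the vertex of an item is output, no caller keeps or recreates the item. So, waste aside, each item is dropped, resolved, or set aside on line~\ref{ln:bundle} at most once. For the same reason it reaches full nodes as a one-item bundle from the pool or from a leaf in at most one phase. Such bundles give $O(gn)$ fronts.

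In a full phase the stretches lie inside the output, and their trees have at least $t$ vertices. So there are $O(n)$ initial bundles in total. Suppose that $j$ edges of a stretch are cut in its phase. Then the stretch meets at most $j+1$ sets $U_I$ of each depth. By Lemma~\ref{lem:closure}(a), a piece of its bundle survives at a full node only if $U_I$ is one of these. Two pieces meet in one node only after a split made for a partial node. Each edge lies in at most two stretches of a phase, so (c) follows.

The same count shows that $O(n)$ pieces survive at leaves. Every other piece is emptied or wasted, so there are $O(n)$ splits. If an edge creates an item in some phase, then in every enclosing phase its tail is in the set $W$ of a leaf and its key is below that leaf's bound. So, waste aside, it enters a pool only once. The nodes therefore make $O(n)$ insertions.

A queue at depth $i$ receives $O(C_iL^5)$ insertions. It also receives $O(L^5)$ blocks from each of at most $2^t+1$ partial children. So it has $O(2^tL^5)$ blocks, and an insertion costs $O(t)$. Only partial nodes hand anything back. This costs $O(C_i)$ for an inner node, which is negligible as in (b), and $\tO(|W|)$ for a leaf.

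The searches on line~\ref{ln:filter} of Algorithm~\ref{alg:node} cost $\tO(Fgn)$. \textsc{Report}, \textsc{Exact} and the phases of rank $0$ cost $\tO(1)$ per output vertex, plus $\tO(t)$ per item that is dropped, wasted, or set aside on line~\ref{ln:bundle}. Here the queue of \textsc{Exact} has $L^{O(1)}$ blocks, and only line~\ref{ln:finish} needs comment. If the loop ended by its size test, a binary heap finishes in time $O(N+ML^{10}\cdot L)=O(|W|)$. Otherwise all remaining keys below $B$ have first coordinate $\re B$. They are compared by $O(\log n)$-bit integers, and an integer priority queue takes expected time $O(\log\log n)$ per operation \cite{Wil83}.
\end{proof}

We turn to the forests. The \emph{owner} of a vertex $u$ at $I$ is the center $z$ minimizing $\dist_I(u,z)$.

\begin{lemma}\label{lem:forest}
In a forest that has been cleaned at $I$, and possibly extended, all downward paths are shortest paths of $G_I$. If $u$ has a downward path to a center $v$, then the owner of $u$ is $v$ or a member of the class.
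\end{lemma}

\begin{proof}
We claim that for all $u,v$ in the forest and all centers $z$ of $G_I$ outside the class,
\[
\lambda(v)\le\lambda(u)+\dist_I(u,v)\qquad\text{and}\qquad\lambda(v)\le\lambda(u)+\dist_I(u,z).
\]
Deleting vertices and enlarging the class preserve both inequalities. Suppose an extension adds $y$ with parent $x$. There is no target at this moment, so $y$ and $z$ are outside the old forest. A shortest path from an old vertex $u$ to either of them leaves the forest along a candidate edge. This proves both inequalities for $v=y$. For $u=y$ they follow from those for $u=x$.

The first inequality shows that downward paths are shortest. If the owner $z$ of $u$ is not a member, the second gives $\dist_I(u,v)=\lambda(v)-\lambda(u)\le\dist_I(u,z)$. Hence $z=v$.
\end{proof}

A vertex $v\in U_I$ is \emph{big at} $I$ if $|\Gamma_I(v)|>\tau$. It is \emph{good} in a phase if it is big at a leaf of that phase, called its leaf.

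Let $p$ be a good leader. While $p\in U_I$, its forest reflects only operations at ancestors of its leaf. Its extensions at one node form a \emph{session}. Cleaning at several successive nodes has the same effect as cleaning at the last of them. We therefore treat an interrupted cleaning as taking place at the visit that completes it.

A \emph{history} lists the depth and the number of extensions of $\sigma\ge1$ sessions, and one further depth. A history determines the forest of $p$ without reference to any coin. Its \emph{test sets} are:
\begin{itemize}
\item the set of vertices added in the last session;
\item each downward path of $\Delta$ vertices after that session;
\item each tree left by deleting the reported vertices at the further depth.
\end{itemize}
Call a good vertex \emph{lucky} if, for every history, each test set $X$, containing $j$ centers, satisfies
\begin{equation}\label{eq:luck}
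|X|\le F(j+\sigma)\qquad\text{and}\qquad j\le(2|X|+F\sigma)/f .
\end{equation}
As $\sigma\le g$, a test set of at least $\Delta$ vertices then has at least two centers. A smaller one has $\tO(g)$ centers.

\begin{lemma}\label{lem:luck}
A good vertex is unlucky with probability at most $L^{-20}$.
\end{lemma}

\begin{proof}
The first condition fails only if $|X|>F\sigma$ and $j$ is below half its mean $|X|/f$. By Chernoff bounds, each condition fails with probability at most $e^{-F\sigma/(8f)}\le L^{-25\sigma}$. There are at most $g\tau^\sigma$ histories with $\sigma$ sessions, each with $O(\tau)$ test sets. Sum over $\sigma$.
\end{proof}

A class is \emph{sound} if all its members are good and lucky and have the same leaf. It is \emph{present} at $I$ if it has a member in $U_I$.

\begin{lemma}[Sound Classes]\label{lem:sound}
Let a sound class with leader $p$ and leaf $J$ be present and cleaned at $I$. Then:
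\begin{enumerate}
\item[(a)] Every attempted extension is possible, and $d(p)+\lambda(y)<B'_J$ for each $y$ in the forest.
\item[(b)] Every tree of the forest contains a member and lies in $U_I$.
\item[(c)] If the target is good, its leaf is not later than $J$.
\end{enumerate}
Consequently, merging a cycle of sound present classes gives a sound class.
\end{lemma}

\begin{proof}
Before any extension the forest has at most $\tau$ vertices, so it misses some $z\in\Gamma_J(p)$. The shortest path from $p$ to $z$ in $G_J$ exists at every ancestor of $J$. By the first inequality in the proof of Lemma~\ref{lem:forest}, it leaves the forest along an edge that offers a label at most $\dist_J(p,z)$. This proves (a).

Labels are lengths of walks from $p$, so $d(y)\le d(p)+\lambda(y)$. By (a), a tree with root $a$ lies in $\Gamma_I(a)$. If $a\ne p$, the tree had at least $\Delta$ vertices when it was cleaned. It thus has two centers, one of them a member, and $a\in U_I$ by Lemma~\ref{lem:closure}(b). Also $p\in U_I$. Lemma~\ref{lem:closure}(a) now gives (b).

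The target $c$ has $d(c)<B'_J$. By Lemma~\ref{lem:closure}(b) it is not big at any node after $J$, which is (c). Around a cycle the leaves never get later, so they are all equal.
\end{proof}

A \emph{fault} is a pair $(c,I)$ such that $c\in U_I$ belongs to an unsound class that is marked or formed at $I$. A walk is \emph{sound} if all classes that it marks or forms are sound and present.

\begin{lemma}\label{lem:fault}
The expected numbers of faults and of unsound walks are $O(n)$.
\end{lemma}

\begin{proof}
Call $y$ \emph{exposed} in a phase if $y\in Y_I\cap U_I$ for some node $I$ of that phase.

\emph{Exposed vertices that are not good.} We count these once per phase. Partial nodes expose at most $F+t$ vertices per wasted item, so $O(n)$ in all. Suppose next that $y$ is big at some node of the phase. Balls only shrink as we descend through the recursion, since graphs and bounds shrink and potentials are non-negative. So $y$ is good in every enclosing phase, and this case occurs at most once per vertex.

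In the remaining case $y$ is exposed at a full node where it is not big. Let $Y'_I$ be the set of vertices for which $I$ is the first such node of the phase. Apply Lemma~\ref{lem:potential}(b) with $U=U_I$ and $R_y=\re B_I-\re d(y)$. This is allowed because $V_y\subseteq\Gamma_I(y)\subseteq U_I$. If $\pi_I(y)\ge R_y$, then in every call of \textsc{Exact} by a leaf below $I$, the shifted distance of $y$ is at least $B^-$. So no phase of lower rank outputs $y$, and this happens to each vertex at most once. Therefore
\[
n\ \ge\ \frac q4\,\mathbb E\sum_I\Bigl(|Y'_I|-\frac{|U_I|}{g^7}\Bigr),
\qquad\text{so}\qquad \mathbb E\sum_I|Y'_I|=O(tn/g^6).
\]

\emph{Culprits.} A \emph{culprit} is an exposed center that is not both good and lucky. The nodes with $y\in U_I$ form a chain, and all work off this chain is undone. Along the chain, the coin of $y$ is inspected only after $y$ is exposed. So exposure is independent of this coin. With Lemma~\ref{lem:luck}, the expected number of culprits is $O(tn/(g^6f)+tnL^{-20})=O(n/g^4)$.

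\emph{Faults.} We blame every unsound class that is present when it is first marked or formed on a culprit. A singleton is itself a culprit. For a merged class, start at a present part and go around the cycle. By Lemma~\ref{lem:sound}, the successor of a sound present part is present, and not all parts are sound. The merged class inherits the blame of the first unsound part, which is present.

A class passes on its blame at most once. Indeed, after the node where it does so, one of its members is reported, and it is never merged again. So the classes that blame one culprit are nested, and together they have fewer than $K$ members. Each member lies in $U_I$ for at most $g$ inner nodes of the phase. This gives at most $Kg=g^4$ faults per culprit.

\emph{Walks.} A walk at a full node starts at a center in $U_I$. By Lemma~\ref{lem:sound} it stays in $U_I$ up to and including its entry into its first unsound class. So each unsound walk has a fault of its own or a wasted front.
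\end{proof}

\begin{lemma}\label{lem:walks}
\textsc{Order} takes expected time $\tO(tn)$. The same bound holds for the number of steps and for $\sum_I|Y_I|$.
\end{lemma}

\begin{proof}
An unsound walk costs $\tO(t)$, so Lemma~\ref{lem:fault} covers these. There are $O(gn)$ walks. Below we consider only classes that are sound and present. Their deletions number $O(1)$ per earlier extension, so we count extensions.

\emph{1. Trees containing a member are deleted $O(gn)$ times.} The root $a$ of such a tree became a root at some cleaning that deleted its reported parent $b$. Its tree then contained a member: either it was deleted at once, or it was kept and Lemma~\ref{lem:sound}(b) applies. Let $I'$ be the node of the previous cleaning. Both $a$ and $b$ are in $U_{I'}$, and $b$ was reported before the later node began while $a$ was not. So $(b,a)$ is cut in this phase. After the walks at $I'$, the vertex $b$ had a downward path to a member. By Lemma~\ref{lem:forest}, the owner of $b$ at $I'$ identifies the class. Hence each cut edge is charged at most $g$ times.

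\emph{2. Targets are lost in cleaning $O(gn)$ times.} Let the link have been created at $I'$. Its \emph{witness} is a path in the undirected tree, at that time, from the target to a member. It lies in $U_{I'}$. If no vertex of the witness has been reported, the loss is counted in part 1. Otherwise the witness has an edge with exactly one reported end, and this edge is cut in this phase.

Each walk creates at most one link into a class marked by an earlier walk. The other links that are created at $I'$ and survive its merges enter previously unmarked classes, so they have distinct targets. The tail of a witness edge is owned by the target or by a member. Hence an edge lies on the witnesses of at most two of these links per node, and each cut edge is charged at most $2g$ times.

\emph{3. Sound walks contain $\tO(gn)$ sessions that are not the first of their leader.} Give a class a token whenever it loses its target or a walk halts at it. There are $O(gn)$ tokens. A class that was marked or formed at an ancestor, and now has no link, received a token at or after its last visit. Consider a later session of a leader at $I$, and let $A$ be its class when $I$ began. If $A$ has no link after cleaning, charge the session to that token.

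Otherwise $A$ is merged at $I$ before the session. Starting from $A$, follow the links that were created before $I$ and survived cleaning. We stay inside the merged class. If we reach a class without such a link, it has a token, because a link is followed as soon as it is created. If we reach a cycle, consider the last node at which one of its links was created. That link was followed there, but the cycle was not merged, so some walk halted on it. Either way, a part of the merged class has a token, and we charge this part. It is merged at only one node. There the classes containing it have at most $1+\log K$ leaders, since a change of leader at least doubles the number of members.

\emph{4. Extensions.} By \eqref{eq:luck}, the $\sigma$-th session of a leader makes at most $F(j+\sigma)$ extensions if it adds $j$ centers. The outputs of all phases contain $O(tn/f)=O(g^2n)$ centers in expectation, which bounds the number of first sessions. With part 3, the values $\sigma$ sum to $\tO(g^2n)$.

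All centers added in a session, except possibly the last, are members by its end. A center enters the forest of its leader as a member for the first time at most $1+\log K$ times. It enters again only after a deletion counted in part 1, and each such tree has $\tO(g)$ centers. So the values $j$ also sum to $\tO(g^2n)$. The number of extensions is $\tO(Fg^2n)=\tO(tn)$.

\emph{5. Other work.} Marking sound present classes costs $\tO(1)$ per center of $U_I$, which is $\tO(g^3n)$ in all. Merging them costs $\tO(Kg^2n)$. At most one followed link into a center finds its class unmarked, so there are at most two nontrivial access paths of links per walk. Building the forests $H$ thus costs $\tO(\Delta gn)=\tO(tn)$. Finally, $|Y_I|$ is at most $F$ per surviving front plus the number of extensions.
\end{proof}

\begin{lemma}\label{lem:jumps}
The expected number of jumps is $\tO(n)$.
\end{lemma}

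\begin{proof}
Fronts at partial nodes are wasted, and a front finds no center with probability at most $L^{-200}$. So consider the fronts in $H$ at a full node $I$.

Take a sound present class with a followed link, and let $a$ be the first vertex of its access path. We represent the edge of $H$ from the class to $a$ by a path in its forest from $a$ to a member. If the link is the only arrival at its target, use a witness. Otherwise use a downward path. One exists because the access path either has $\Delta$ vertices, and so two centers, or starts at a root. An edge of a tree $T_c$ represents itself. Call an edge of $H$ \emph{broken} if what it represents contains an edge cut at $I$.

Let a graph edge have a tail with owner $z$. By Lemma~\ref{lem:forest}, it can be used only in $T_z$, by a link that is the only arrival at $z$, or by the link of the class of $z$. So each cut edge breaks $O(1)$ edges of $H$.

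From each front climb in $H$ until the next edge is broken, or we are at a root of some $T_c$ with $c$ in an unsound class, or we are at a root of $H$. The climb stays in $U_I$. Indeed, it enters $T_c$ at a vertex $a\in U_I$ with $d(a)+\dist_I(a,c)<B'_I$. For a front this holds because it survived, and for a class it holds by Lemma~\ref{lem:sound}. All paths to the root of $T_c$ are shortest paths, so Lemma~\ref{lem:closure}(a) applies.

We count the stopping points. Broken edges give $O(n)$. Stops of the second kind are faults. A root of $H$ is a class at which a walk halted. That walk is unsound, or made $t$ steps, or marked $K$ centers of $U_I$. By Lemmas~\ref{lem:fault} and~\ref{lem:walks}, the expected number of roots is $\tO(n)+O(gtn/(fK))=\tO(n)$.

The climbs with a common stopping point form a subtree of $H$, and these subtrees are disjoint. In preorder, the stopping point therefore changes $\tO(n)$ times. Fronts with a common stopping point either share one vertex, so that there are at most three, or have their vertices in $U_J$ for one child $J$.

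It remains to consider neighboring fronts with vertices in the same $U_J$. Their keys are at least the bound returned by the previous child, if there is one. If a key is at least $B'_J$, that item never survives as a front again, and this happens $O(n)$ times. The other keys lie between these two bounds. Every listed front with a key in this range is the front of a bundle given to $J$, or was wasted in an earlier child. If the range has at most $2C_{i+1}$ listed fronts, the pair is not a jump. If it has more, at least half of them were wasted, and Lemma~\ref{lem:count}(b) pays for all such pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:phase} the top call returns all distances, whatever the random choices. By Lemmas~\ref{lem:count}, \ref{lem:walks} and~\ref{lem:jumps}, everything except \textsc{FindPotential} takes expected time $\tO(tn)$. By Lemmas~\ref{lem:potential} and~\ref{lem:walks}, the calls to \textsc{FindPotential} take expected time
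\[
\tO\bigl(q\,(g^{63}\,tn+\tau\,gn)\bigr)=\tO(g^{69}n)=\tO(tn).
\]
Here $t=O(\log^{69/139}n)$, and $n$ is linear in the number of edges of the input.
\end{proof}

\begin{thebibliography}{DMMSY25}
\small

\bibitem[Coh97]{Coh97} E.~Cohen. Size-estimation framework with applications to transitive closure and reachability. \emph{J. Comput. Syst. Sci.} 55(3), 1997.

\bibitem[Dij59]{Dij59} E.~W. Dijkstra. A note on two problems in connexion with graphs. \emph{Numer. Math.} 1, 1959.

\bibitem[DLX18]{DLX18} R.~Duan, K.~Lyu, Y.~Xie. Single-source bottleneck path algorithm faster than sorting for sparse graphs. \emph{ICALP} 2018.

\bibitem[DMMSY25]{DMMSY25} R.~Duan, J.~Mao, X.~Mao, X.~Shu, L.~Yin. Breaking the sorting barrier for directed single-source shortest paths. \emph{STOC} 2025. arXiv:2504.17033.

\bibitem[DMSY23]{DMSY23} R.~Duan, J.~Mao, X.~Shu, L.~Yin. A randomized algorithm for single-source shortest path on undirected real-weighted graphs. \emph{FOCS} 2023.

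\bibitem[DMSY26]{DMSY26} R.~Duan, X.~Mao, X.~Shu, L.~Yin. A faster directed single-source shortest path algorithm. \emph{ICALP} 2026. arXiv:2602.07868.

\bibitem[FT87]{FT87} M.~L. Fredman, R.~E. Tarjan. Fibonacci heaps and their uses in improved network optimization algorithms. \emph{J. ACM} 34(3), 1987.

\bibitem[GGST86]{GGST86} H.~N. Gabow, Z.~Galil, T.~Spencer, R.~E. Tarjan. Efficient algorithms for finding minimum spanning trees in undirected and directed graphs. \emph{Combinatorica} 6(2), 1986.

\bibitem[GHM26]{GHM26} I.~Gholami, M.~Hajiaghayi, D.~Mittal. Linear minimum cut and near-linear single-source shortest paths. arXiv:2611.34911, 2026.

\bibitem[GZ26]{GZ26} V.~Grishin, A.~L. Zabokritskiy. Improved bounds for directed SSSP in sparse and intermediate-density graphs. arXiv:2611.26453, 2026.

\bibitem[HHRTT24]{HHRTT24} B.~Haeupler, R.~Hlad\'{\i}k, V.~Rozho\v{n}, R.~E. Tarjan, J.~T\v{e}tek. Universal optimality of Dijkstra via beyond-worst-case heaps. \emph{FOCS} 2024.

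\bibitem[HK99]{HK99} M.~R. Henzinger, V.~King. Randomized fully dynamic graph algorithms with polylogarithmic time per operation. \emph{J. ACM} 46(4), 1999.

\bibitem[HLLZ26]{HLLZ26} I.~M. Hair, G.~Z. Li, J.~Li, J.~Zhang. Bellman-Ford in almost-linear time. arXiv:2607.19346, 2026.

\bibitem[Joh77]{Joh77} D.~B. Johnson. Efficient algorithms for shortest paths in sparse networks. \emph{J. ACM} 24(1), 1977.

\bibitem[KR26]{KR26} A.~Kadria, L.~Roditty. A faster undirected single-source shortest path algorithm. arXiv:2609.15247, 2026.

\bibitem[PR05]{PR05} S.~Pettie, V.~Ramachandran. A shortest path algorithm for real-weighted undirected graphs. \emph{SIAM J. Comput.} 34(6), 2005.

\bibitem[Tho99]{Tho99} M.~Thorup. Undirected single-source shortest paths with positive integer weights in linear time. \emph{J. ACM} 46(3), 1999.

\bibitem[Tho04]{Tho04} M.~Thorup. Integer priority queues with decrease key in constant time and the single source shortest paths problem. \emph{J. Comput. Syst. Sci.} 69(3), 2004.

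\bibitem[UY91]{UY91} J.~D. Ullman, M.~Yannakakis. High-probability parallel transitive-closure algorithms. \emph{SIAM J. Comput.} 20(1), 1991.

\bibitem[Wil83]{Wil83} D.~E. Willard. Log-logarithmic worst-case range queries are possible in space $\Theta(N)$. \emph{Inf. Process. Lett.} 17(2), 1983.

\end{thebibliography}

\end{document}
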